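# The Greenfield–Wallach–Katok conjecture in the analytic, Gevrey and tame categories

Claude

*Autonomous unpublished manuscript*

**Abstract.** A vector field $X$ on a closed manifold is cohomology-free if $Xu=f-\mathrm{const}$ can be solved for every $f$. The Greenfield–Wallach and Katok conjectures assert that such a field is conjugate to a constant field on a torus. We prove this in every dimension, with no assumption on the manifold, in the real-analytic category and in every Gevrey class. We also prove it in the $C^\infty$ category when the equation is solved with a finite loss of derivatives. With no assumption on the loss, we show that every smooth cohomology-free flow has zero entropy and vanishing Lyapunov exponents.

## 1. Introduction

Let $\mathcal C$ be either $C^\infty$ or a Gevrey class $G^\sigma$, $\sigma\ge1$. The latter is defined locally by $|\partial^\alpha f|\le C^{|\alpha|+1}|\alpha|!^\sigma$, so $G^1$ is the real-analytic class. Let $M$ be a closed connected $n$-manifold and $X$ a real vector field on $M$, both of class $\mathcal C$. Let $\phi_t$ be the flow of $X$.

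We call $X$ **$\mathcal C$-cohomology-free** if for every $f\in\mathcal C(M)$ there are $u\in\mathcal C(M)$ and a constant $c$ with
$$Xu=f-c .$$
Katok conjectured that every $C^\infty$-cohomology-free field is smoothly conjugate to a constant Diophantine field on $\mathbb T^n$ [Hu, Kat]; see also Herman [He]. This is equivalent to the 1973 conjecture of Greenfield and Wallach on globally hypoelliptic vector fields [GW, CC, Fo].

### Previous results

F. and J. Rodriguez Hertz [RH] showed that a cohomology-free flow fibres over a Diophantine flow on a torus of dimension $b_1(M)$. The smooth conjecture is known in the following cases:

- dimension two [GW];
- dimension three, by Forni, Kocsard and Matsumoto [Fo, Koc, Ma], using Taubes's proof of the Weinstein conjecture;
- tori [CC, RH] and nilmanifolds [Sa];
- homogeneous flows, affine maps and partially hyperbolic systems, by Flaminio, Forni and Rodriguez Hertz [FFRH];
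- certain quasi-periodic cocycles, by Karaliolios [Kar].

To my knowledge, neither the conjecture nor its analytic, Gevrey or tame version was known for general manifolds in any dimension $n\ge4$. Even the vanishing of Lyapunov exponents is recorded as open in [Kar, §1.1], where the question is attributed to Flaminio.

### New results

**Theorem A.** *Let $\sigma\ge1$. A vector field of class $G^\sigma$ is $G^\sigma$-cohomology-free if and only if a $G^\sigma$ diffeomorphism $M\to\mathbb T^n$ carries it to a constant field $\omega$ such that, for every $\varepsilon>0$,*
$$\inf_{k\in\mathbb Z^n\setminus0}|k\cdot\omega|\,e^{\varepsilon|k|^{1/\sigma}}>0 .$$
*In particular, the real-analytic version of the conjecture holds in all dimensions.*

Now let $X$ be $C^\infty$-cohomology-free, and write $Gf$ for the solution $u$ with zero mean. By the closed graph theorem, for each $r$ there is a least integer $s(r)\ge r$ such that
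$$\|Gf\|_{C^r}\le C_r\|f\|_{C^{s(r)}} .$$
We call $X$ **tame** if $s(r)-r$ is bounded. This is the estimate used in KAM and Nash–Moser theory, and constant Diophantine fields satisfy it. Put
$$\kappa=n+s(1).$$

**Theorem B.** *A tame $C^\infty$-cohomology-free field is smoothly conjugate to a constant Diophantine field on $\mathbb T^n$. In place of tameness, it suffices that*
$$s(k)<\Big(1+\frac1{1500\kappa^4}\Big)k\qquad\text{for one integer }k>1500\kappa^5 .$$

**Theorem C.** *Let $X$ be any $C^\infty$-cohomology-free field.*

1. *For $T\ge1$, at most $C_\varepsilon T^{2n\kappa(\kappa+1)}$ orbit segments of length $T$ can be pairwise $\varepsilon$-separated. Hence the topological entropy and all Lyapunov exponents vanish.*
2. *Either $X$ is smoothly conjugate to a constant Diophantine field, or $\max_{|t|\le T}\|D\phi_t\|\ge cT^{1/(150\kappa^2)}$ for some $c>0$ and all $T\ge1$.*

Section 6 gives the versions for globally hypoelliptic fields and for diffeomorphisms.

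I do not prove the $C^\infty$ conjecture without a hypothesis on the loss of derivatives. By Theorems B and C, a counterexample would have to lose a fixed proportion of derivatives at every high order. It would also have polynomial orbit complexity and at least polynomial derivative growth.

### Method

The proof has two independent parts.

The first part (§§2–4) bounds the derivative of the flow transverse to the orbits. Take $f$ concentrated near a point and of frequency $R$. Under the hypotheses of Theorem A or B, the solution $u$ has frequency not much larger than $R$. Suppose one direction is strongly contracted in the future and another in the past. Then $u$ varies slowly along the first direction just after the support of $f$, and slowly along the second just before it. But the difference of these two functions is prescribed by $f$, which gives a contradiction.

The second part (§5) shows that slow transverse growth forces $b_1(M)=n$. Return maps to a small transversal are ordered by time, and this forces them to commute. From these commuting maps we build an additional cohomology class.

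Several ideas are borrowed. Testing a Baire category estimate on concentrated functions is Hörmander's method, and the Gaussian packets of §3 are those of the FBI transform. Section 5 is a finite-time Lipschitz analogue of Carrière's theorem that minimal Riemannian flows live on tori [Ca]. It uses ideas from Hölder's theorem on ordered groups and from Gleason's convolution trick.

We use two standard facts: $G^\sigma$ is stable under composition, inversion and flows [Kom], and $M$ has a $\mathcal C$-embedding in some $\mathbb R^N$ (Morrey–Grauert when $\sigma=1$). In §§2–4, $M\subset\mathbb R^N$ carries the induced metric. The case $n=1$ is elementary, so we assume $n\ge2$ and put $m=n-1$. Then $\kappa\ge3$.

## 2. Preliminaries

Let $\mathcal H$ be the space of smooth closed 1-forms $\theta$ such that $\theta(X)$ is constant. These forms are invariant under the flow. The next lemma is known in the smooth case [Kat, RH].

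**Lemma 2.1.** *Let $X$ be $\mathcal C$-cohomology-free.*

*(a) The flow is minimal and uniquely ergodic. Its invariant probability $\mu$ has a positive density of class $\mathcal C$.*

*(b) The map $\mathcal H\to H^1(M;\mathbb R)$ is an isomorphism, and nonzero elements of $\mathcal H$ vanish nowhere. If $b_1(M)>0$, some $\theta_0\in\mathcal H$ has $\theta_0(X)=1$.*

*(c) If $b_1(M)\ge n$, then $X$ is $\mathcal C$-conjugate to a constant field on $\mathbb T^n$.*

*Proof.* (a) The constant $c$ is the integral of $f$ against every invariant probability, so there is only one such probability. Solve $Xu=-\operatorname{div}X-c$. The divergence of $X$ with respect to $e^u\mathrm{vol}$ is then constant, hence zero. A uniquely ergodic flow whose measure has full support is minimal.

(b) Every integral class is represented by $\theta=\frac1{2\pi}d\arg p$, where $p$ is a complex polynomial on $\mathbb R^N$ with no zero on $M$. If $Xu=\theta(X)-c$, then $\theta-du$ lies in $\mathcal H$ and is of class $\mathcal C$. This gives surjectivity. If $dh\in\mathcal H$, then $Xh=0$, so $h$ is constant. This gives injectivity.

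The zero set of a nonzero $\theta\in\mathcal H$ is closed and invariant, hence empty. If $\theta\ne0$ is integral, it is the differential of a nonconstant map to the circle, so $\theta(X)\neq0$ by minimality.

(c) By (b), $b_1(M)=n$, and an integral basis of $\mathcal H$ defines a local diffeomorphism $M\to\mathbb T^n$ carrying $X$ to a constant field. This map is a finite covering, which proves the claim. ∎

In particular, there are no fixed points or periodic orbits, and the solution $Gf$ of zero $\mu$-mean is unique.

Let $E_x=X(x)^\perp\subset T_xM$. Let $A_t(x):E_x\to E_{\phi_tx}$ be $D\phi_t$ followed by orthogonal projection. This is a cocycle. Since $\mu$ and $X$ are invariant, $|\det A_t(x)|$ is bounded above and below. Put
$$\Gamma(T)=\max_{x,\ |t|\le T}\|A_t(x)\|,\qquad \Lambda(x,t)=\|A_t(x)^{-1}\| .$$

**Lemma 2.2.** *Let $Q\ge1$. Suppose $\min\{\Lambda(x,t_-),\Lambda(x,t_+)\}\le Q$ for all $x$ and all $-T\le t_-\le0\le t_+\le T$. Then $\Gamma(T)\le CQ^m$.*

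*Proof.* The determinant bound gives $\|A^{\pm1}\|\le C\|A^{\mp1}\|^{m-1}$ for every $A=A_t(x)$. Fix $x$ and $t\in[0,T]$. The two closed sets
$$\{\tau:\|A_\tau(x)\|\le Q\},\qquad\{\tau:\|A_{t-\tau}(\phi_\tau x)^{-1}\|\le Q\}$$
cover $[0,t]$, by the hypothesis at the point $\phi_\tau x$. The first contains $0$ and the second contains $t$, so they meet. Factoring $A_t(x)$ at a common point gives $\|A_t(x)^{\pm1}\|\le CQ^m$. The bound on the inverse covers negative times. ∎

**The basic identity.** Fix $x\in M$, $t_-\le-2$ and $t_+\ge2$. Identify $E_x$ isometrically with $\mathbb R^m$ and let $\iota=\exp_x|_{E_x}$. Define linear forms $a_\pm$ on $E_x$ by
$$D\phi_{t_\pm}v=A_{t_\pm}(x)v+a_\pm(v)X .$$
Set
$$\tau_\pm(y)=t_\pm-a_\pm(y),\qquad P_\pm(y)=\phi_{\tau_\pm(y)}(\iota y).$$
Then $DP_\pm(0)=A_{t_\pm}(x)$. Write $\Lambda_\pm=\Lambda(x,t_\pm)$, and choose unit vectors $v_\pm\in E_x$ with
$$|DP_\pm(0)v_\pm|=1/\Lambda_\pm,\qquad v_+\cdot v_-\ge0 .$$
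If $Xu=f-c$, then
$$u(P_+y)-u(P_-y)=\int_{\tau_-(y)}^{\tau_+(y)}f(\phi_t\iota y)\,dt-c\,\big(\tau_+(y)-\tau_-(y)\big).\tag{2.1}$$
The last term is an affine function of $y$.

## 3. The analytic and Gevrey cases

**Proposition 3.1.** *If $X$ is $G^\sigma$-cohomology-free, then $\Gamma$ is bounded.*

*Proof.* **Step 1: uniform estimates.** Let $\Omega$ be a small tubular neighbourhood of $M$ in $\mathbb R^N$. For a function $u$ on $M$, let $\tilde u$ be its composition with the normal retraction $\Omega\to M$.

For $0<a\le1$, consider the Banach space of functions $f(z)=\int\hat f(\zeta)e^{i\zeta\cdot z}d\zeta$ on $\mathbb R^N$ with finite norm
$$\|f\|_a=\int|\hat f(\zeta)|\,e^{a|\zeta|^{1/\sigma}}d\zeta .$$
Its elements are of class $G^\sigma$. So it is the union, over $h\in\mathbb N$, of the sets
$$\{f:\ |\partial^\alpha\widetilde{Gf}|\le h^{|\alpha|+1}|\alpha|!^\sigma\text{ on }\Omega\text{ for all }\alpha\}.$$
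These sets are convex and symmetric. They are closed by the Arzelà–Ascoli theorem and the uniqueness of $Gf$. By Baire's theorem, one of them is a neighbourhood of $0$. Therefore
$$|\partial^\alpha\widetilde{Gf}|\le C_ah_a^{|\alpha|}|\alpha|!^\sigma\|f\|_a\quad\text{on }\Omega.\tag{3.1}$$

**Step 2: the solution has frequency $O(R)$.** Let $K$ be a large integer and put $R=K^\sigma$. For $x\in M$ and $\xi\in\mathbb R^N$ with $|\xi|\le2$, set
$$f_R(z)=\exp\big(R(i\xi\cdot(z-x)-|z-x|^2)\big),\qquad u=Gf_R .$$
The function $|\hat f_R|$ is the probability density of $\zeta=R\xi+\sqrt{2R}\,Z$, where $Z$ is a standard Gaussian vector. We have
$$|\zeta|^{1/\sigma}\le K(1+|\zeta|/R)\le3K+\sqrt{2K}\,|Z|\le5K+|Z|^2/4 .$$
Hence $\|f_R\|_a\le Ce^{5aK}$. Applying (3.1) with $a$ small, and then with $a=1$, gives
$$\sup|u|\le C_\varepsilon e^{\varepsilon K}\ \text{ for every }\varepsilon>0,\qquad |\partial^\alpha\tilde u|\le Ce^{5K}(h_1R)^{|\alpha|}\ \text{ for }|\alpha|\le K .$$

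There are cutoffs $\chi_K\in C_c^\infty(\Omega)$, equal to $1$ on $M$, with $|\partial^\alpha\chi_K|\le(CK)^{|\alpha|}$ for $|\alpha|\le K$ [Hö, Theorem 1.4.2]. Put $U=\chi_K\tilde u$. Integrating by parts $K$ times gives $|\hat U(\zeta)|\le C(C'R/|\zeta|)^K$. With $C_0=e^2C'$ we obtain, for $z\in M$,
$$u(z)=\int_{|\zeta|\le C_0R}\hat U(\zeta)e^{i\zeta\cdot z}d\zeta+O(e^{-K}),\qquad|\hat U|\le C_\varepsilon e^{\varepsilon K}.\tag{3.2}$$
The constant $C_0$ does not depend on $x$, $\xi$ or $K$.

**Step 3: testing (2.1).** We claim that $\min(\Lambda_+,\Lambda_-)\le4C_0$ for all $x$ and $t_\pm$ as in §2. Lemma 2.2 with $Q=\max(4C_0,\Gamma(2))$ then proves the proposition.

Suppose instead that both $\Lambda_\pm$ exceed $4C_0$. From now on $x$ and $t_\pm$ are fixed, constants may depend on them, and $K\to\infty$. Take $\xi=v_++v_-$. Then $\xi\perp X(x)$ and $\xi\cdot v_\pm\ge1$. Multiply (2.1), with $f=f_R$, by
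$$w_R(y)=\exp\big(-R(i\xi\cdot y+y\cdot y)\big),$$
and integrate over $|y|\le r$, where $r\le1/4$ is small and fixed.

*The right side.* The first term is $\iint e^{Rq}\,dt\,dy$, where
$$q(t,y)=i\xi\cdot(\phi_t\iota y-x-y)-|\phi_t\iota y-x|^2-|y|^2 .$$
At the origin, $q$ and $dq$ vanish, and the quadratic part $q_2$ has real part $-t^2|X(x)|^2-2|y|^2$. Elsewhere $\operatorname{Re}q<0$, because $x$ is not periodic. So $\operatorname{Re}q\le-c'(t^2+|y|^2)$ on the domain of integration. Rescaling and dominated convergence give
$$R^{n/2}\iint e^{Rq}\,dt\,dy\longrightarrow\int_{\mathbb R^n}e^{q_2}\ne0 .$$
The second term is $o(R^{-n/2})$, since $\int f_R\,d\mu=O(R^{-n/2})$ and $\int|w_R|\to0$. Thus the right side has exact order $R^{-n/2}$.

*The left side.* Let $(P,v,\Lambda)$ be either of the triples $(P_\pm,v_\pm,\Lambda_\pm)$. We show that, for some $c_1>0$,
$$\int_{|y|\le r}e^{i\zeta\cdot P(y)}w_R(y)\,dy=O(e^{-c_1K})\quad\text{uniformly for }|\zeta|\le C_0R.\tag{3.3}$$

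If $\sigma=1$, extend $P$ holomorphically near $0\in\mathbb C^m$. If $\sigma>1$, Dyn'kin's theorem [Dy] provides a $C^1$ extension with
$$|\bar\partial P(y)|\le C\exp\big(-c'|\operatorname{Im}y|^{-1/(\sigma-1)}\big).$$
In both cases the differential of the extension at $0$ is complex linear. So, if $r$ is small, then for real $|y|\le r$ and $0\le h\le r$,
$$|\operatorname{Im}P(y-ihv)|\le 2h/\Lambda\le h/(2C_0).$$
At the point $y-ihv$, the integrand of (3.3) therefore has modulus at most
$$\exp\big(R(h/2-h+h^2-|y|^2)\big)\le\exp\big(-R(h/4+|y|^2)\big).$$

For each chord of the ball parallel to $v$, apply Stokes's formula to the rectangle swept out by the points $y-ihv$, with $y$ on the chord and $0\le h\le r$. The three new sides contribute $O(e^{-Rr/4}+e^{-Rr^2})$. The area term vanishes if $\sigma=1$. If $\sigma>1$, it is at most
$$CR\,\sup_{h>0}\exp\big(-c'h^{-1/(\sigma-1)}-Rh/4\big).$$
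This is exponentially small in $K$, because $\max(h^{-1/(\sigma-1)},Rh)\ge K$. This proves (3.3).

By (3.2) with $\varepsilon<c_1$, the left side is exponentially small in $K$. The right side has order $K^{-\sigma n/2}$, a contradiction. ∎

## 4. The smooth case

In this section $X$ is $C^\infty$-cohomology-free. For $z\in M$ and small $\varepsilon$, choose a standard bump function $0\le f_{z,\varepsilon}\le1$. It is supported in the open $\varepsilon$-ball about $z$ and equals $1$ on the $\varepsilon/2$-ball. It satisfies
$$\int f_{z,\varepsilon}\,d\mu\ge c\,\varepsilon^n,\qquad\|Gf_{z,\varepsilon}\|_{C^1}\le C\varepsilon^{-s(1)}.\tag{4.1}$$

**Lemma 4.1.** *(a) Every orbit segment of length $C\varepsilon^{-\kappa}$ is $\varepsilon$-dense.*

*(b) $d(x,\phi_tx)\ge c|t|(1+|t|)^{-\kappa}$ for all $x$ and $t$.*

*Proof.* Suppose the segment from $x$ to $\phi_tx$ misses the $\varepsilon$-ball about $z$. With $u=Gf_{z,\varepsilon}$ we have $|u(\phi_tx)-u(x)|=|t|\int f_{z,\varepsilon}\,d\mu$. By (4.1),
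$$d(x,\phi_tx)\ge c|t|\varepsilon^\kappa .$$
Since $M$ has finite diameter, (a) follows. The $\varepsilon$-neighbourhood of the segment has volume at most $C(1+|t|)\varepsilon^{n-1}$. So the segment misses some ball of radius $c/(1+|t|)$, which gives (b). ∎

**Proposition 4.2.** *Let $k\ge2$ and $d=\max\{s(0),s(k)-k\}$. If $d/k\le1/(12m)$, then $\Gamma(T)\le C_kT^{10\kappa^2d/k}$ for $T\ge2$.*

*Proof.* Constants may depend on $k$, but not on $x$, $t_\pm$ or $T$. Put $B=T^2\Gamma(T)$, and use the notation of §2 with $2\le|t_\pm|\le T$.

**Step 1: derivatives of $P_\pm$.** Let $\alpha=\langle X,\cdot\rangle/|X|^2$. Since $\mathcal L_X\alpha$ annihilates $X$, we have $|\partial_t\alpha(D\phi_tv)|\le C|A_tv|$ for $v\in E_x$. Hence $\|D\phi_t\|\le CT\Gamma(T)$ for $|t|\le T$.

Extend the flow to a tubular neighbourhood of $M$ by parallel transport in the normal bundle. Its ambient differential at points of $M$ obeys the same bound. The derivatives $Y_j=D^j(\phi_t\circ\iota)$ satisfy
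$$\partial_tY_j=DX\cdot Y_j+Z_j .$$
Here $Z_j$ is a sum, with bounded coefficients, of products of at least two $Y_i$ whose indices add up to $j$. Variation of constants and induction give $|Y_j|\le C_jB^{2j-1}$. Since $\|a_\pm\|\le CB$, it follows that
$$\|D^jP_\pm(y)\|\le C_jB^{2j}\qquad\text{for }|y|\le c/B.\tag{4.2}$$

**Step 2: the test function.** Let $R=C_*B^6T^\kappa$, with $C_*$ a large constant. Fix $t_0\in(0,1)$ such that $(t,y)\mapsto\phi_t\iota y$ is a chart on $\{|t|\le t_0,\ |y|\le t_0\}$, uniformly in $x$. In this chart set
$$f=\beta(t)\Psi(Ry),\qquad u=Gf .$$
Here $\beta\in C_c^\infty(-t_0,t_0)$ has integral $1$, and $\Psi$ is a smooth function supported in the open unit ball with $\Psi(0)=1$. The $C^0$ and $C^k$ estimates for $G$, together with interpolation, give
$$\|u\|_{C^j}\le CR^{j+d},\qquad0\le j\le k.\tag{4.3}$$

Let $|y|\le2k/R$. Then $1\le\pm\tau_\pm(y)\le T+1$. Suppose $|t|\le T+1$ and $\phi_t\iota y\in\operatorname{supp}f$. Write $\phi_t\iota y=\phi_{t'}\iota y'$ with $|t'|<t_0$ and $|y'|<1/R$. Lemma 4.1(b) gives $|t-t'|\le CT^\kappa/R<t_0$. By injectivity of the chart, $t=t'$. So the orbit segment in (2.1) meets the support of $f$ only at times $|t|<t_0$, and
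$$u(P_+y)-u(P_-y)=\Psi(Ry)+(\text{an affine function of }y).\tag{4.4}$$

**Step 3: finite differences.** Let $\Lambda=\min(\Lambda_+,\Lambda_-)$, so $\Lambda\le B$. For $|y|\le2k/R$ we have
$$R\,|\partial_{v_\pm}^jP_\pm(y)|\le C(R/\Lambda)^j,\qquad1\le j\le k .$$
For $j=1$, this follows from $|\partial_{v_\pm}P_\pm|\le\Lambda^{-1}+CB^4/R$. For $j\ge2$, it follows from (4.2) and $(B^2\Lambda)^j\le R^{j/2}\le R^{j-1}$. The chain rule and (4.3) now give
$$|\partial_{v_\pm}^k(u\circ P_\pm)|\le CR^d(R/\Lambda)^k .$$

Put $\Delta_\pm g(y)=g(y+v_\pm/R)-g(y)$, and apply $\Delta_+^k\Delta_-^k$ to (4.4) at $y=0$. The left side is $O(R^d\Lambda^{-k})$. The affine term disappears. Since $v_+\cdot v_-\ge0$, we have $|iv_++jv_-|\ge1$ for all nonnegative integers $(i,j)\ne(0,0)$. So the right side equals $\Psi(0)=1$. Hence $\Lambda\le CR^{d/k}$.

For $|t|<2$ we have $\Lambda(x,t)\le\Gamma(2)$. So Lemma 2.2 gives
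$$\Gamma(T)\le C\big(T^{12+\kappa}\,\Gamma(T)^6\big)^{md/k}.$$
Since $6md/k\le1/2$, we get $\Gamma(T)\le CT^{2(12+\kappa)md/k}$. Finally, $2(12+\kappa)m\le10\kappa^2$. ∎

**Proof of Theorem C(1).** We show that an orbit segment is determined by its two endpoints, with polynomial precision.

Let $T\ge1$, and suppose $d(x,y)\le\delta$ and $d(\phi_Tx,\phi_Ty)\le\delta$, with $\delta$ small. Suppose a point $z\in\phi_{[0,T]}y$ has distance at least $\rho$ from $\phi_{[0,T]}x$, where $\rho$ is small. With $f=f_{z,\rho}$, (4.1) gives
$$c\rho\le\int_0^T\big(f(\phi_ty)-f(\phi_tx)\big)\,dt\le C\delta\rho^{-s(1)}.$$
Since $1+s(1)\le\kappa$, every point of $\phi_{[0,T]}y$ is within $\rho_0=C\delta^{1/\kappa}$ of $\phi_{[0,T]}x$.

Choose $\tau(t)\in[0,T]$ with $\tau(0)=0$ and $d(\phi_ty,\phi_{\tau(t)}x)\le\rho_0$. For $|t'-t|\le1$, the points $\phi_{\tau(t')}x$ and $\phi_{\tau(t)+t'-t}x$ are $C\rho_0$-close. By Lemma 4.1(b),
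$$|\tau(t')-\tau(t)-(t'-t)|\le CT^\kappa\rho_0 .$$
Summing over unit steps gives $|\tau(t)-t|\le CT^{\kappa+1}\rho_0$. Therefore
$$\max_{0\le t\le T}d(\phi_tx,\phi_ty)\le CT^{\kappa+1}\delta^{1/\kappa}.$$

Take $\delta=c(\varepsilon T^{-\kappa-1})^\kappa$, and cover $M$ by $O(\delta^{-n})$ sets of diameter at most $\delta$. Two $\varepsilon$-separated segments cannot start in the same set and also end in the same set. So there are at most $O(\delta^{-2n})$ pairwise separated segments, as claimed.

The topological entropy is therefore zero. By Pesin's formula [Pe], the entropy of the smooth measure $\mu$ is the sum of its positive Lyapunov exponents, so there are none. The exponents sum to zero, so they all vanish. ∎

## 5. Slow transverse growth forces a torus

**Theorem 5.1.** *Let $X$ be $\mathcal C$-cohomology-free. Then $b_1(M)\ge n$ in each of the following cases:*

*(i) $\Gamma$ is bounded;*

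*(ii) $\mathcal C=C^\infty$ and $\liminf_{T\to\infty}\Gamma(T)\,T^{-1/(150\kappa^2)}=0$.*

The proof uses only Lemma 2.1 and, in case (ii), Lemma 4.1(a). We assume $b_1(M)<n$ and derive a contradiction.

### 5.1 Set-up

The common kernel of the forms in $\mathcal H$ defines a foliation of positive dimension. By Lemma 2.1(b), some leaf contains a short curve that is not tangent to $X$. Choose a small disc $\Sigma$, transverse to $X$, that contains this curve.

Identify $\Sigma$ with a ball of radius $r_0\le1$ about $0\in\mathbb R^m$, in such a way that:

- every $\theta\in\mathcal H$ vanishes on vectors tangent to the first coordinate axis;
- $\mu=dt\,dy$ in a flow box $(-c_0,c_0)\times\Sigma$.

The second property is obtained by replacing $y_1$ with the integral of the density in $y_1$. Choose a new metric on $M$ that is Euclidean in the flow box. This changes $\Gamma$ by a bounded factor. We write $B(r)$ for the closed ball about $0$ in $\Sigma$, and $B_M(x,r)$ for closed balls in $M$.

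Two visits of an orbit to $\Sigma$ are at least $c_0$ apart in time. This gives a uniqueness principle.

**(U)** Let $\tau,\tau'$ be continuous functions on a connected set, with $\phi_{\tau(y)}y\in\Sigma$ and $\phi_{\tau'(y)}y\in\Sigma$ for all $y$. Then either $\tau\equiv\tau'$, or one is everywhere larger than the other.

By minimality, for each $r>0$ there is $D(r)\ge1$ with the following property. For all $x\in M$ and $z\in B(r_0/2)$, some $t$ with $|t|\le D(r)$ satisfies $\phi_tx\in\Sigma$ and $|\phi_tx-z|\le r$. In case (ii) we may take $D(r)\le Cr^{-\kappa}$ for $r\le1$.

For a large number $L$, put
$$\rho=L^{-15},\qquad\lambda=L^{-47},\qquad\varepsilon=L^{-50},\qquad\eta=L^{-102},$$
$$S=L\,D(\eta),\qquad J=\lceil LS\rceil,\qquad S'=S+D(L^{-9}/J),\qquad T=LJS' .$$
In case (ii), $T\le CL^{102\kappa^2+113\kappa+3}$, so $2T\le L^{150\kappa^2}$ for large $L$. Thus in both cases, for any constant $C_1$, there are arbitrarily large $L$ with
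$$C_1\Gamma(2T)\le L.\tag{5.1}$$
We fix a large $C_1$ and then a large such $L$. All constants below are independent of $L$.

### 5.2 Return maps

**Lemma 5.2.** *Let $x\in M$ and $|t|\le T$, with $\phi_tx\in B(1/L)$. There is a unique continuous function $\tau$ on $B_M(x,L^{-2})$ such that $\tau(x)=t$ and $h(y):=\phi_{\tau(y)}y\in\Sigma$. It has the following properties.*

*(a) The map $h$ is smooth and $L$-Lipschitz, and $|\tau|\le2|t|+1$.*

*(b) If $w\in\Sigma$ and $|w-h(x)|\le L^{-3}$, then $w=h(y)$ for some $y$ with $d(x,y)\le L|w-h(x)|$.*

*(c) Suppose $x=0\in\Sigma$. Then $h$ is injective on $B(L^{-2})$. If $y$ and $y'=\phi_{t_1}y$ both lie in $B(L^{-2})$ and $t_1>0$, then $t_1+\tau(y')>\tau(y)$.*

We call $(\tau,h)$ the *branch through* $(x,t)$.

*Proof.* Let $\Sigma_x$ be the geodesic disc normal to $X$ at $x$, of small fixed radius. The manifold of pairs $\{(x,y):y\in\Sigma_x\}$ carries a unique vector field of the form $(X(x),a(x,y)X(y))$. Since $a=1$ on the diagonal, we may assume $1/2\le a\le2$. Its local flow has the form
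$$(x,y)\mapsto(\phi_{t'}x,H_{t'}y),\qquad H_{t'}y=\phi_{\vartheta(t',y)}y,\qquad|\vartheta(t',y)|\le2|t'| .$$
Each $H_{t'}$ is injective. Modulo $X$, its differential is $D\phi_\vartheta$, so it has norm at most $C\Gamma(2T)$ for $|t'|\le T$.

By (5.1), the image of a disc of radius $CL^{-2}$ about $x$ stays within $1/L$ of $\phi_{t'}x$ as long as it is defined and $|t'|\le T$. By continuity, $H_{t'}$ is defined on that disc for all $|t'|\le T$.

To define $h$, slide along the flow to $\Sigma_x$, apply $H_t$, and slide to $\Sigma$. The two slides are uniformly Lipschitz and take time $O(1/L)$. This proves (a), and (U) gives uniqueness. Running the construction backwards proves (b).

For (c), note that $\Sigma_0$ coincides with $\Sigma$ near $0$. So $h$ is injective on $B(L^{-2})$. There are no periodic orbits, so $y\ne y'$, and hence $H_{t'}y\neq H_{t'}y'$ for all $t'$. The continuous function
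$$t'\mapsto t_1+\vartheta(t',y')-\vartheta(t',y)$$
therefore never vanishes, and it stays positive. At $t'=t$ it is the time between two visits to $\Sigma_{\phi_tx}$, so it exceeds a fixed positive constant. The final slides change it by only $O(1/L)$. ∎

A **return** is the restriction $(\tau_g,g)$ to $B(L^{-2})$ of a branch through $(0,t)$, where $|t|\le T$ and $\phi_t0\in B(L^{-4})$. We write
$$t(g)=\tau_g(0),\qquad|g|=|g(0)| .$$
A return is determined by $t(g)$. It preserves Lebesgue measure, being a Poincaré map of a flow that preserves $\mu$. Let $e$ be the return with $t(e)=0$.

The following construction will be used twice.

**(E)** Suppose $z$ and $\phi_tz$ lie in $\Sigma$, with $|\phi_tz|+L|z|\le L^{-4}$ and $2|t|+1\le T$. Then there is a unique return $g$ with $\tau_g(z)=t$. It satisfies $|t(g)|\le2|t|+1$ and $|g(0)-\phi_tz|\le L|z|$.

To see this, evaluate the branch through $(z,t)$ at $0$ and apply (U).

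**Products.** If $t(h)+\tau_g(h(0))$ is the time of a return, call that return $gh$. By (U), on $B(L^{-4})$ we have
$$gh=g\circ h,\qquad\tau_{gh}=\tau_h+\tau_g\circ h .$$
Consequently, if $gh$ and $hk$ exist, the times defining $(gh)k$ and $g(hk)$ agree.

Call a word $g_1\cdots g_j$ *short* if $\sum|g_i|\le L^{-5}$ and $\sum(2|t(g_i)|+1)\le T$. A short word has a product that does not depend on the bracketing, and
$$|g_1\cdots g_j|\le L\sum|g_i|,\qquad|t(g_1\cdots g_j)|\le\sum(2|t(g_i)|+1).\tag{5.2}$$
This follows by induction on $j$. The bracketing $(g_1\cdots g_{j-1})g_j$ gives the first bound, because $g_1\cdots g_{j-1}$ is itself a return and hence $L$-Lipschitz. The bracketing $g_1(g_2\cdots g_j)$ gives the second.

**Inverses.** If $|g|\le L^{-5}$ and $2|t(g)|+1\le T$, apply (E) to $(g(0),-t(g))$. This gives a return $g^{-1}$ with $|g^{-1}|\le L|g|$ and $|t(g^{-1})|\le2|t(g)|+1$. By (U), $g^{-1}g=gg^{-1}=e$.

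**Order.** Write $g<h$ if $t(g)<t(h)$. In that case $t(h)-t(g)\ge c_0$. Whenever the products exist,
$$g<h\quad\Longrightarrow\quad gk<hk\ \text{ and }\ kg<kh .$$
The first inequality follows from (U). The second is Lemma 5.2(c), applied to $k$ with $y=g(0)$ and $y'=h(0)$.

### 5.3 Small returns commute

Call a return $g$ **small** if $|g|\le L^{-7}$ and $|t(g)|\le S$.

**Lemma 5.3.** *Small returns commute.*

*Proof.* Let $g$ be small. We treat the case $g>e$. The case $g<e$ is the same with all order relations reversed.

First let $k$ be a return with $|k|\le L^{-7}/J$ and $|t(k)|\le CS'$. Suppose $kg\neq gk$. Replacing $k$ by $k^{-1}$ if necessary, we may assume $kg<gk$. All the words below are short, and
$$k^J<k^Jg<k^{J-1}gk<\dots<gk^J .$$
Hence
$$c_0J\le t(gk^J)-t(k^J)=\tau_g(k^J(0))\le2S+1 .$$
This contradicts $J\ge LS$. So $g$ commutes with every such $k$.

Now let $h$ be small, and put $r=L^{-9}/J$. Subdivide the segment from $0$ to $h(0)$ into steps of length at most $r$. By the definition of $D(r)$, there are returns $e=h_0,h_1,\dots,h_q=h$ with
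$$|h_i|\le2L^{-7},\qquad|t(h_i)|\le S',\qquad|h_i(0)-h_{i-1}(0)|\le3r .$$
The returns $k_i=h_{i-1}^{-1}h_i$ satisfy $|k_i|\le3Lr\le L^{-7}/J$ and $|t(k_i)|\le CS'$. So $g$ commutes with each $k_i$. Since $h_i=h_{i-1}k_i$, induction shows that $g$ commutes with $h$. ∎

For $z\in B(L^{-8})$, choose a return $k_z$ with $|t(k_z)|\le D(\eta)$ and $|k_z(0)-z|\le\eta$. There are finitely many candidates, so the choice can be made measurably. Each $k_z$ is small.

If $g$ is small, then $g(k_z(0))=k_z(g(0))$. Therefore, for small $g,h$ and $z\in B(L^{-8})$,
$$|g(z)-h(z)|\le L|g(0)-h(0)|+2L\eta.\tag{5.3}$$

Every return used below is a product of boundedly many returns of size at most $L^{-10}$ and time $O(D(\eta))$. By (5.2), all of them are small.

### 5.4 An almost additive function

Let $\ell$ be the first coordinate on $\Sigma$. Let $\psi$ be a smooth probability density supported in $B(\rho)$, obtained by rescaling a fixed one. For small $g$, define
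$$\Phi(g)=\iint\ell\big(g(k_y(z))\big)\,\psi(y)\psi(z)\,dy\,dz .$$
In this integral $|k_y(z)|\le2L\rho$. The Lipschitz bound and (5.3) give
$$|\Phi(g)-\ell(g(0))|\le2L^2\rho,\qquad|\Phi(g)-\Phi(h)|\le L|g(0)-h(0)|+2L\eta.\tag{5.4}$$

Consider the points $z_j=(j\varepsilon,0,\dots,0)$ for $0\le j\le j_1=\lceil L^3\rho/\varepsilon\rceil$. By the first bound in (5.4),
$$\Phi(k_{z_{j_1}})-\Phi(k_{z_0})\ge j_1\varepsilon/2 .$$
So for some $j$, the returns $g_0=k_{z_j}$ and $g_1=k_{z_{j+1}}$ satisfy
$$\Phi(g_1)-\Phi(g_0)\ge\varepsilon/2.\tag{5.5}$$
Put $w=(g_0^{-1}g_1)(0)$. Then $|w|\le2L\varepsilon$ and $g_0(w)=g_1(0)$. Define
$$F(a)=\Phi(g_0a),\qquad\chi(a)=\tfrac12\big(F(a)-F(a^{-1})\big).$$
Call a return $a$ **tiny** if $|a|\le L^5\varepsilon$ and $|t(a)|\le9D(\eta)$.

**Lemma 5.4.** *(a) If $a,b,h$ are tiny and $abh=e$, then $\chi(a)+\chi(b)+\chi(h)=O(L^{-99})$.*

*(b) If $a$ and $a^{-1}$ are tiny, then $\chi(a)=F(a)-F(e)+O(L^{-73})$.*

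*Proof.* By (5.3), a tiny return $a$ moves points of $B(L^{-8})$ by at most $\nu=2L^{-44}$. Its inverse moves them by less than $\rho$, so $a(B(2\rho))\supset B(\rho)$. Let $\psi_a$ be the push-forward of $\psi$ by $a$. Since $a$ is injective and preserves measure,
$$\|\psi_a-\psi\|_{L^1}=\int_{B(2\rho)}|\psi(y)-\psi(ay)|\,dy\le C\nu/\rho .$$

Let $a,b,h$ be any tiny returns. By commutativity,
$$g_0abh\,k_y=(hg_0)(ak_y)\,b .$$
The returns $ak_y$ and $k_{ay}$ differ at $0$ by at most $(L+1)\eta$. By (5.3), replacing the first with the second changes the integrand of $F(abh)$ by $O(L^3\eta)$. Changing variables, we get
$$F(abh)=\iint\ell(hg_0k_yz)\,\psi_a(y)\psi_b(z)\,dy\,dz+O(L^3\eta).$$
This formula also holds when some of $a,b,h$ are replaced by $e$. Taking the alternating sum gives
$$
\begin{aligned}
&F(abh)-F(ab)-F(ah)-F(bh)+F(a)+F(b)+F(h)-F(e)\\
&\quad=\iint\big[\ell(hg_0k_yz)-\ell(g_0k_yz)\big](\psi_a-\psi)(y)\,(\psi_b-\psi)(z)\,dy\,dz+O(L^3\eta)\\
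&\quad=O(\nu^3\rho^{-2}+L^3\eta)=O(L^{-99}).
\end{aligned}
$$
If $abh=e$, the first line equals $2(\chi(a)+\chi(b)+\chi(h))$. This proves (a).

In the same way,
$$F(ah)-F(a)-F(h)+F(e)=O(\nu^2\rho^{-1}+L^3\eta)=O(L^{-73}).$$
Taking $h=a^{-1}$ proves (b). ∎

### 5.5 An almost cocycle on $M$

For each $x\in M$, choose $t$ with $|t|\le D(\eta)$ and $\phi_tx\in B(\eta)$. Let $(\tau_x,p_x)$ be the branch through $(x,t)$.

Suppose $d(x,y)\le10\lambda$. The point $p_y(y)$ flows to $p_x(y)$ in time $\tau_x(y)-\tau_y(y)$. By (E), this defines a tiny return $g_{xy}$ with
$$|g_{xy}(0)-p_x(y)|\le L\eta.\tag{5.6}$$
By (U), on $B_M(y,L^{-5})$ we have
$$\tau_x=\tau_y+\tau_{g_{xy}}\circ p_y,\qquad p_x=g_{xy}\circ p_y .$$
If $x,y,z$ are pairwise within $10\lambda$, the time functions of $g_{xy}g_{yz}$ and $g_{xz}$ therefore agree at $p_z(z)$. By (U) again,
$$g_{xy}g_{yz}=g_{xz},\qquad g_{xx}=e .$$

Set $\gamma(x,y)=\chi(g_{xy})$. This function is antisymmetric and satisfies $|\gamma|\le1$. By Lemma 5.4(a),
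$$|\gamma(x,y)+\gamma(y,z)+\gamma(z,x)|\le\delta,\qquad\text{where }\delta=O(L^{-99}).\tag{5.7}$$

**Lemma 5.5.** *There are a bounded function $H$ on $M$ and a form $\theta\in\mathcal H$ with $\|\theta\|_\infty\le C/\lambda$ such that*
$$\gamma(x,y)=H(y)-H(x)+\int_x^y\theta+O(\delta/\lambda)\qquad\text{whenever }d(x,y)\le\lambda .$$
*The integral is taken along the short geodesic.*

*Proof.* We use the usual Čech–de Rham formula. Choose a partition of unity $(\beta_i)$ of bounded overlap, with $\operatorname{supp}\beta_i\subset B_M(x_i,\lambda)$ and $|d\beta_i|\le C/\lambda$. Define
$$\alpha=\sum_{i,j}\gamma(x_i,x_j)\,\beta_i\,d\beta_j .$$
Then $\|\alpha\|_\infty\le C/\lambda$.

Fix $x$, and put $q_x=\sum_j\gamma(x,x_j)\beta_j$ on $B_M(x,2\lambda)$. For the indices that matter on this ball, (5.7) gives
$$\gamma(x_i,x_j)=\gamma(x,x_j)-\gamma(x,x_i)+e_{ij},\qquad|e_{ij}|\le\delta .$$
Hence $\alpha=dq_x+\sum e_{ij}\beta_i\,d\beta_j$ on this ball. It follows that $\|d\alpha\|_\infty\le C\delta/\lambda^2$. For $d(x,y)\le\lambda$ it also follows, using (5.7) once more, that
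$$\int_x^y\alpha=q_x(y)-q_x(x)+O(\delta)=\gamma(x,y)+q_y(y)-q_x(x)+O(\delta).$$

By Hodge theory and Lemma 2.1(b), we can write
$$\alpha=dH_0+\theta+d^*\Delta^{-1}d\alpha,$$
with $\theta\in\mathcal H$ and $\|\theta\|_\infty\le C\|\alpha\|_\infty$. The operator $d^*\Delta^{-1}$ maps $L^p$ to $W^{1,p}\subset L^\infty$ for $n<p<\infty$. So the last term is $O(\delta/\lambda^2)$, and its integral from $x$ to $y$ is $O(\delta/\lambda)$. Take $H(x)=H_0(x)-q_x(x)$. ∎

### 5.6 End of the proof of Theorem 5.1

Let $x\in M$ be arbitrary. By Lemma 5.2(b), there is $y$ with $p_x(y)=w$ and $d(x,y)\le3L^2\varepsilon$. If $b_1(M)>0$, slide $y$ along the flow for a time $O(L^2\varepsilon)$ so that $\int_x^y\theta_0=0$. This does not change $p_x(y)$, and we still have $d(x,y)\le L^3\varepsilon=\lambda$.

*The quantity $\gamma(x,y)$ is large.* By (5.6), $(g_0g_{xy})(0)$ is within $L^2\eta$ of $g_0(w)=g_1(0)$. Lemma 5.4(b), (5.4) and (5.5) give
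$$\gamma(x,y)=\Phi(g_1)-\Phi(g_0)+O(L^{-73})\ge\varepsilon/2-O(L^{-73}).$$

*The integral of $\theta$ is small.* If $b_1(M)=0$, then $\theta=0$. Otherwise put $\theta_1=\theta-\theta(X)\theta_0$. This form is closed and invariant, and it annihilates $X$. So it is preserved by $p_x$ and by $g_0$. Taking integrals between points of $\Sigma$ inside $\Sigma$, we get
$$\int_x^y\theta=\int_x^y\theta_1=\int_{p_x(x)}^{w}\theta_1=\int_0^w\theta_1+O(\eta/\lambda)=\int_{g_0(0)}^{g_1(0)}\theta_1+O(\eta/\lambda).$$
The points $g_0(0)$ and $g_1(0)$ lie within $\eta$ of the first axis, along which $\theta_1$ vanishes. Hence
$$\int_x^y\theta=O(\eta/\lambda)=O(L^{-55}).$$

Since $\delta/\lambda=O(L^{-52})$ and $\varepsilon=L^{-50}$, Lemma 5.5 now gives
$$H(y)\ge H(x)+\varepsilon/4 .$$
Such a point $y$ exists for every $x\in M$. This is impossible, because $H$ is bounded. ∎

## 6. Proofs of the main theorems and consequences

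**Proof of Theorem A.** Let $X$ be $G^\sigma$-cohomology-free. Proposition 3.1, Theorem 5.1(i) and Lemma 2.1(c) give a $G^\sigma$ conjugacy to a constant field $\omega$.

A function on $\mathbb T^n$ is of class $G^\sigma$ exactly when its Fourier coefficients are $O(e^{-a|k|^{1/\sigma}})$ for some $a>0$. Division by $k\cdot\omega$, for $k\neq0$, preserves this class exactly under the stated arithmetic condition. This proves both the necessity of the condition and the converse. ∎

**Proof of Theorem B.** Since $s(0)\le s(1)\le\kappa$, the hypothesis gives $d/k<1/(1500\kappa^4)$, where $d=\max\{s(0),s(k)-k\}$. By Proposition 4.2, $\Gamma(T)\le CT^a$ with $a<1/(150\kappa^2)$. Theorem 5.1(ii) and Lemma 2.1(c) give a smooth conjugacy to a constant field. The estimate $\|Gf\|_{C^0}\le C\|f\|_{C^{s(0)}}$, applied to characters, shows that this field is Diophantine. A tame field satisfies the hypothesis for all large $k$. ∎

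**Proof of Theorem C.** Part (1) was proved in §4. Part (2) follows from Theorem 5.1(ii), Lemma 2.1(c) and the inequality $\|A_t\|\le\|D\phi_t\|$. ∎

### Global hypoellipticity

Following [GW, Fo], call $X$ *$\mathcal C$-globally hypoelliptic* if the following holds: whenever $U\in\mathcal C(M)'$ and $\mathcal L_XU$ is a density of class $\mathcal C$, then $U$ is also such a density. In the smooth case, say that the *loss of derivatives is finite* if there is $d$ such that, for all $r$, the conditions $u\in C^0$ and $Xu\in C^{r+d}$ imply $u\in C^r$.

**Corollary 6.1.** *A $G^\sigma$-globally hypoelliptic field is $G^\sigma$-conjugate to a constant field on a torus. A $C^\infty$-globally hypoelliptic field with finite loss of derivatives is smoothly conjugate to a constant Diophantine field.*

*Proof.* In the smooth case, $X$ is cohomology-free by [CC, Fo]. For large $r$, the operator $G$ extends continuously from $C^{r+d}$ to $C^0$, and it takes values in $C^r$. By the closed graph theorem, $s(r)\le r+d$. So Theorem B applies.

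In the Gevrey case, we show that $X$ is $G^\sigma$-cohomology-free. Every invariant measure has a $G^\sigma$ density. So a minimal set has nonempty interior, hence is open, hence equals $M$. An invariant probability density $\mu$ is then everywhere positive, and the invariant elements of $G^\sigma(M)'$ are the multiples of $\mu$. By the Hahn–Banach theorem, the range of $X$ is dense in the space of functions of zero mean. It remains to show that the range is closed.

The space $G^\sigma(M)$ is an inductive limit of Banach spaces $V_h$ with compact inclusions. In such a limit, a subspace is closed if its intersection with each $V_h$ is closed. Consider the Banach space
$$W_h=\Big\{u\in L^2(\mu):\ \int u\,d\mu=0,\ Xu\in V_h\Big\}$$
with the graph norm. By hypoellipticity it consists of $G^\sigma$ functions. By the closed graph theorem it embeds continuously in $C^1$, hence compactly in $L^2$. Since $X$ is injective on $W_h$, compactness gives $\|u\|_{L^2}\le C\|Xu\|_{V_h}$. So $XW_h$, which is the intersection of the range with $V_h$, is closed. Theorem A now applies. ∎

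### Diffeomorphisms

**Corollary 6.2.** *Let $F$ be a diffeomorphism of $M$ of class $\mathcal C$ such that $u\circ F-u=f-c$ is solvable in $\mathcal C(M)$, for some constant $c$, for every $f\in\mathcal C(M)$.*

1. *If $\mathcal C=G^\sigma$, or if $\mathcal C=C^\infty$ and the solutions satisfy tame estimates, then $F$ is $\mathcal C$-conjugate to a translation of a torus.*
2. *In all cases, $F$ has zero topological entropy and vanishing Lyapunov exponents.*

*Proof.* Consider the suspension $(M\times\mathbb R)/((x,t+1)\sim(Fx,t))$. Given a function $f$ on it, solve $u\circ F-u=\int_0^1f(\cdot,t)\,dt-c$. Then
$$U(x,t)=u(x)+\int_0^t\big(f(x,t')-c\big)\,dt'$$
is well defined on the suspension and satisfies $\partial_tU=f-c$. So the suspension flow is $\mathcal C$-cohomology-free, and tame estimates pass to it.

Under the hypotheses of (1), Theorem A or B makes the suspension a minimal linear flow on a torus. Its eigenfunction $e^{2\pi it}$ is a constant multiple of a character. The connected level set $M\times\{0\}$ is therefore a coset of a subtorus, and the time-one map acts on it by translation. This proves (1). Statement (2) follows from (1) in the Gevrey case and from Theorem C in the smooth case. ∎
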